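\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\Zv}{\mathbb{Z}[v^{\pm1}]}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title[Primes of quantum $SL_3$ via canonical bases]{The Prime Spectrum of Quantum $SL_3$ and its Semi-classical Limit via Canonical Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fryer proved that the prime spectrum of quantum $SL_3$ is homeomorphic to the Poisson prime spectrum of $SL_3$, by a case-by-case comparison of the way in which their 36 strata fit together. We give a short proof with no cases: after rescaling by powers of $q^{1/2}$, the dual canonical basis defines a linear bijection $\OO_q(SL_3)\to\OO(SL_3)$ which carries the prime ideals onto the Poisson prime ideals. The same argument works for every simply connected simple algebraic group.
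\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected simple algebraic group with Weyl group $W$. By work of Hodges and Levasseur \cite{HL} and Joseph \cite{Jo}, the prime spectrum of $\OO_q(G)$ splits into strata indexed by $W\times W$, each of which is the spectrum of a Laurent polynomial ring. These rings are known explicitly: see \cite{GLen} for $SL_3$ and \cite{Ya} in general. The Poisson primes of the semi-classical limit $\OO(G)$ are described by the same data \cite{KZ}. This gives a bijection between the two spectra, and one expects their topologies to agree as well.

\begin{conjecture}\label{conj}
(A case of \cite[Conjecture~9.1]{Go}; see also \cite[Conjecture~4.7]{Ya}.) Let $k$ be algebraically closed of characteristic zero and let $q\in k^\times$ not be a root of unity. There is a homeomorphism $spec(\OO_q(G))\to pspec(\OO(G))$ which restricts to a homeomorphism $prim(\OO_q(G))\to pprim(\OO(G))$.
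\end{conjecture}

The difficulty lies in the inclusions between primes from different strata. For $SL_2$ they can be listed by hand \cite{Go}. Brown and Goodearl \cite{BG} proposed encoding them in an auxiliary commutative algebra for each comparable pair of strata (see also \cite{FY}), and Fryer used this approach to prove the following.

\begin{theorem}\label{thm:SL3}
\cite[Theorem~1.2]{Fr} Conjecture~\ref{conj} holds for $G=SL_3$.
\end{theorem}

Fryer's proof first builds a Poisson version of the Brown--Goodearl framework. It then uses explicit generators of the primitive and Poisson primitive ideals to check that the framework applies, constructs suitable Ore sets, and compares the auxiliary algebras in eight families of cases. We know of no simpler proof in the literature. (A cluster-theoretic proof of the statement on primitive ideals for $SL_n(\mathbb{C})$ was announced in the preprint \cite{Zw}, but the later paper \cite{Fr} treats that problem as open.)

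We avoid all of these steps by not determining the inclusions at all. If the bijection of spectra is induced by a bijection of the algebras themselves, then it preserves inclusions automatically.

\begin{theorem}\label{thm:intro}
(Theorem~\ref{thm:main}) Let $G$, $k$ and $q$ be as above. There is a linear bijection $\Phi:\OO_q(G)\to\OO(G)$ such that $P\mapsto\Phi(P)$ is a homeomorphism $spec(\OO_q(G))\to pspec(\OO(G))$, which restricts to a homeomorphism $prim(\OO_q(G))\to pprim(\OO(G))$.
\end{theorem}

Theorem~\ref{thm:SL3} is the case $G=SL_3$. We work with general $G$ because specializing would not shorten anything; to our knowledge the result is new for groups other than $SL_2$ and $SL_3$.

Like \cite{Fr}, we start from the known description of the individual strata. Our other ingredient is the standard theory of canonical bases. Both are recalled in Section~\ref{sec:background}. In Section~\ref{sec:basis} we show that the ideal attached to a stratum is spanned by dual canonical basis elements, and that modulo this ideal the relevant minors multiply basis elements to basis elements. Section~\ref{sec:poisson} translates the classification of symplectic leaves into the language of ideals, and Section~\ref{sec:homeo} constructs $\Phi$.

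The idea of comparing spectra through a linear bijection comes from the treatment of quantum affine space by Goodearl and Letzter \cite{GLet} and by Oh, Park and Shin \cite{OPS}, where the basis consists of monomials. Multiplicative properties like the one in Section~\ref{sec:basis} are known in related settings: see \cite{Ca,Ki} for quantum unipotent groups and \cite{Zh} for quantum matrices. Our rescaling is of the kind used to normalize monomials in quantum cluster algebras \cite{BZ}. What is new here is the use of a single basis to treat all of the strata at once.

\section{Background and Definitions}\label{sec:background}

From now on $k$ and $q$ are as in Conjecture~\ref{conj}, and we fix a square root $q^{1/2}\in k$. Write $A=\OO_q(G)$ and $R=\OO(G)$. A \emph{Poisson prime} of $R$ is a prime ideal $P$ with $\{R,P\}\subseteq P$, and a \emph{Poisson primitive} ideal is the largest Poisson ideal inside some maximal ideal. In each of the four spectra, the closed sets are the sets $\{P: P\supseteq X\}$ for arbitrary subsets $X$ of the algebra.

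Let $B_\pm$ be opposite Borel subgroups of $G$, let $T=B_+\cap B_-$, and let $\omega_1,\dots,\omega_r$ be the fundamental weights. The $W$-invariant form $(\ ,\ )$ on weights is normalized so that short roots have square length $2$.

Let $U$ be the quantized enveloping algebra over $\mathbb{Q}(v)$, with the coproduct of \cite{Lu,Ja,Ya}:
\[\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.\]
Its quasi-$R$-matrix has the form $\Theta=1\otimes 1+\sum_{\nu>0}\Theta_\nu$ with $\Theta_\nu\in U^-_{-\nu}\otimes U^+_\nu$. For dominant $\lambda$, let $V^+(\lambda)$ be the simple module with highest weight vector $\eta^+_\lambda$ of weight $\lambda$, and $V^-(\lambda)$ the simple module with lowest weight vector $\eta^-_\lambda$ of weight $-\lambda$.

These modules and their tensor products have canonical bases. We identify each module with the $\Zv$-lattice spanned by its canonical basis, write $\{m^*\}$ for the basis dual to a canonical basis $\{m\}$, and use a bar for the semilinear involution fixing the canonical basis. The matrix coefficients $c(\phi,m):u\mapsto\phi(um)$ multiply by the rule
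\[c(\phi,m)\,c(\xi,n)=c(\phi\otimes\xi,\,m\otimes n).\]
We use four standard facts.

\begin{itemize}
\item[\textbf{(C1)}] \cite[27.3.2, 27.3.6]{Lu} The canonical basis of $M\otimes N$ consists of elements $m\diamond n$, where $m,n$ run over the canonical bases of $M,N$. Here $m\diamond n$ is the unique element which is fixed by $\Psi=\Theta\circ(\bar{\ }\otimes\bar{\ })$ and differs from $m\otimes n$ by a $v^{-1}\mathbb{Z}[v^{-1}]$-combination of basic tensors $m'\otimes n'$. The tensors in this combination have $\wt m'<\wt m$ and $\wt n'>\wt n$. The operation $\diamond$ is associative.

\item[\textbf{(C2)}] \cite[27.1.7, 21.1.2]{Lu} The embeddings $V^\pm(\lambda+\mu)\to V^\pm(\lambda)\otimes V^\pm(\mu)$ with $\eta^\pm_{\lambda+\mu}\mapsto\eta^\pm_\lambda\otimes\eta^\pm_\mu$ send canonical basis elements to canonical basis elements.

\item[\textbf{(C3)}] \cite[\S3.2]{Ka93}, \cite[Proposition~8.2.2]{Ka94} For $w=(w_+,w_-)\in W\times W$, let $V^\pm_w(\lambda)\subseteq V^\pm(\lambda)$ be the Demazure module generated over the integral form of $U^\pm$ by the canonical basis element of weight $\pm w_\pm\lambda$. Then $V^\pm_w(\lambda)$ is spanned over $\Zv$ by a subset of the canonical basis.

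\item[\textbf{(C4)}] \cite[25.2.1, 29.5]{Lu}, \cite{Lu09} Let $\bB$ be the set of all functions
\[c(m^*,\,\eta^-_\mu\otimes\eta^+_\lambda),\]
where $\lambda,\mu$ are dominant and $m$ is in the canonical basis of $V^-(\mu)\otimes V^+(\lambda)$. Then $\bB$ is a basis (the \emph{dual canonical basis}) of a $\Zv$-algebra $\bO$, whose specializations over $k$ at $v=q$ and $v=1$ are $A$ and $R$.
\end{itemize}

The semi-classical limit bracket on $R$ is the standard Poisson structure on $G$. For $G=SL_3$ these are the algebras studied in \cite{Fr} (see \cite[I.7]{BGbook}). Their generators $X_{ij}\in A$ and $Y_{ij}\in R$ are the matrix coefficients of the natural module, with $X_{11}X_{12}=qX_{12}X_{11}$, $\{Y_{11},Y_{12}\}=Y_{11}Y_{12}$, and so on.

Giving $c(m^*,n)$ the weight $(\wt m,\wt n)$ defines gradings on $\bO$, $A$ and $R$, and the elements of $\bB$ are homogeneous. For homogeneous $f,g$ of weights $(\alpha,\beta)$, $(\alpha',\beta')$, put
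\[\langle f,g\rangle=(\alpha,\alpha')-(\beta,\beta').\]
Since $\alpha-\beta$ and $\alpha'-\beta'$ lie in the root lattice, $\langle f,g\rangle$ is an integer and $\langle f,f\rangle$ is even.

\begin{definition}\label{def:J}
Fix $w\in W\times W$. Let $I^\pm_w\subseteq\bO$ be the span of the $c(\xi,\eta^\pm_\lambda)$, where $\lambda$ is dominant and $\xi\in V^\pm(\lambda)^*$ vanishes on $V^\pm_w(\lambda)$. Put
\[\bJ_w=\bO I^+_w+I^-_w\bO,\]
and write $J_w$ for the $k$-span of its image in $A$ or in $R$. For $1\le i\le r$ let $c_i^\pm=c(n^*,\eta^\pm_{\omega_i})$, where $n$ is the canonical basis element of weight $\pm w_\pm\omega_i$ in $V^\pm(\omega_i)$.
\end{definition}

For $SL_3$ the $c_i^\pm$ are (quantum) minors. The next lemma is well known \cite[9.1.5]{Jo}; we include the proof to fix the signs.

\begin{lemma}\label{lem:comm}
$J_w$ is a two-sided ideal of $A$. For homogeneous $f\in A/J_w$, and for $x=c_i^-$ and $y=c_i^+$, we have
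\begin{equation}\label{eq:comm}
fx=q^{\langle f,x\rangle}xf,\qquad yf=q^{\langle f,y\rangle}fy.
\end{equation}
\end{lemma}

\begin{proof}
Work at $v=q$. The map $n\otimes m\mapsto q^{-(\wt m,\wt n)}\Theta(m\otimes n)$ is a module isomorphism $N\otimes M\to M\otimes N$ \cite[Theorem~7.3]{Ja}. If $m$ is a lowest weight vector or $n$ is a highest weight vector, then $\Theta$ fixes $m\otimes n$. In that case homogeneous elements $f=c(\phi,m)$ and $g=c(\xi,n)$ satisfy
\[fg=q^{-\langle f,g\rangle}gf+\textstyle\sum c(\xi\circ E,n)\,c(\phi\circ F,m),\]
with $E\in U^+$ and $F\in U^-$ homogeneous of non-zero weight. Since $V^\pm_w(\lambda)$ is $U^\pm$-stable, induction on the weight of $\xi$ (respectively $\phi$) gives $I^+_wA\subseteq AI^+_w$ and $AI^-_w\subseteq I^-_wA$. Hence $J_w$ is an ideal. If $g=c_i^+$ then every $c(\xi\circ E,n)$ lies in $I^+_w$, and if $f=c_i^-$ then every $c(\phi\circ F,m)$ lies in $I^-_w$. This gives \eqref{eq:comm}.
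\end{proof}

Let $A_w$ and $R_w$ be the localizations of $A/J_w$ and $R/J_w$ at the $2r$ elements $c_i^\pm$. The $W$-invariance of the form gives $\langle c_i^+,c_j^+\rangle=\langle c_i^-,c_j^-\rangle=0$, so elements with the same sign commute. We may therefore set $c^\pm_\lambda=\prod_i(c_i^\pm)^{n_i}$ for any weight $\lambda=\sum n_i\omega_i$. The relations \eqref{eq:comm} then hold for all homogeneous $f\in A_w$ and all $x=c^-_\mu$, $y=c^+_\lambda$.

\begin{definition}\label{def:z}
Let $\mathcal{I}=\{i: w_+\omega_i=w_-\omega_i=\omega_i\}$. In either $A_w$ or $R_w$, let $z_1,\dots,z_d$ be the elements
\[c_i^+\quad(i\in\mathcal{I})\qquad\text{and}\qquad (c^-_\lambda)^{-1}c^+_\lambda,\]
where $\lambda$ runs over a fixed basis of $\{\lambda\in\bigoplus_{i\notin\mathcal{I}}\mathbb{Z}\omega_i: w_+\lambda=w_-\lambda\}$. Let $Z_w$ be a Laurent polynomial ring over $k$ in $d$ indeterminates.
\end{definition}

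We can now state the description of the quantum strata. It is due to Hodges--Levasseur and Joseph, with the centres determined in \cite{HL,GLen} for $SL_3$ and in \cite{Ya} in general. It makes no assertion about inclusions between different strata.

\begin{theorem}\label{thm:quantum}
\cite[Theorem~1.1 and \S2]{Ya} The $c_i^\pm$ are regular in $A/J_w$, and sending the indeterminates to $z_1,\dots,z_d$ identifies $Z_w$ with the centre of $A_w$. For $\pp\in spec(Z_w)$, let $P_A(w,\pp)$ be the preimage of $\pp A_w$ in $A$. Then $(w,\pp)\mapsto P_A(w,\pp)$ is a bijection
\[\textstyle\bigsqcup_{w\in W\times W}spec(Z_w)\longrightarrow spec(A),\]
and $P_A(w,\pp)$ is primitive if and only if $\pp$ is maximal.
\end{theorem}

\section{A basis compatible with every stratum}\label{sec:basis}

The following proposition is the heart of the proof. It is a statement over $\Zv$ in which no powers of $v$ appear, so it reads the same in $A$ as in $R$.

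\begin{proposition}\label{prop:basis}
Let $w\in W\times W$.
\begin{enumerate}
\item $\bJ_w$ is spanned over $\Zv$ by a subset of $\bB$.
\item For $b\in\bB$ and $1\le i\le r$, each of $b\,c_i^+$ and $c_i^-\,b$ is congruent modulo $\bJ_w$ to an element of $\bB\cup\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take dominant weights $\mu,\nu,\lambda$ and put
\[M=V^-(\mu)\otimes V^+(\nu),\quad \eta=\eta^-_\mu\otimes\eta^+_\nu,\quad N=V^+(\lambda),\quad N'=V^+_w(\lambda).\]
Consider the multiplication map
\[\pi:M^*\otimes N^*\to\bO,\qquad \phi\otimes\xi\mapsto c(\phi,\eta)\,c(\xi,\eta^+_\lambda)=c(\phi\otimes\xi,\,\eta\otimes\eta^+_\lambda).\]
By (C2) and (C1), the embedding $V^-(\mu)\otimes V^+(\nu+\lambda)\to M\otimes N$ sends canonical basis elements to canonical basis elements. Its transpose therefore sends dual basis elements to dual basis elements or to $0$. The embedding takes $\eta^-_\mu\otimes\eta^+_{\nu+\lambda}$ to $\eta\otimes\eta^+_\lambda$, so (C4) gives
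\begin{equation}\label{eq:pi}
\pi\big((m\diamond n)^*\big)\in\bB\cup\{0\}\quad\text{for all canonical basis elements }m,n.
\end{equation}

By (C3), $N'$ is stable under the bar involution as well as under $U^+$, so $M\otimes N'$ is stable under $\Psi$. For $n\in N'$, the recursive construction of $m\diamond n$ \cite[24.2.1]{Lu} thus takes place inside $M\otimes N'$. By unitriangularity, the $m\diamond n$ with $n\in N'$ form a basis of $M\otimes N'$. Hence its annihilator $M^*\otimes N'^{\perp}$ is spanned by the $(m\diamond n)^*$ with $n\notin N'$. Now $\bO I^+_w$ is the sum of the modules $\pi(M^*\otimes N'^\perp)$ over all $\mu,\nu,\lambda$, so by \eqref{eq:pi} it is spanned by a subset of $\bB$.

Next write $b=c(m_0^*,\eta)$ for suitable $\mu,\nu,m_0$. Take $\lambda=\omega_i$, and let $n_0$ be the canonical basis element of weight $w_+\omega_i$. For $n\in N'$ we have $\wt n\ge\wt n_0$, so by (C1) the difference $m\diamond n-m\otimes n$ involves no tensor with second factor $n_0$. It follows that $m_0^*\otimes n_0^*$ and $(m_0\diamond n_0)^*$ agree on the basis of $M\otimes N'$ found above. Their difference therefore lies in $M^*\otimes N'^\perp$, and applying $\pi$ gives
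\[b\,c_i^+\equiv\pi\big((m_0\diamond n_0)^*\big)\pmod{\bO I^+_w}.\]
By \eqref{eq:pi}, the right-hand side is in $\bB\cup\{0\}$.

For $I^-_w\bO$ and $c_i^-b$, use the embedding $V^-(\lambda+\mu)\otimes V^+(\nu)\to V^-(\lambda)\otimes M$ instead. The argument is the same: $\Theta$ acts on the first tensor factor through $U^-$, the submodule $V^-_w(\lambda)$ is $U^-$-stable, and all of its weights are $\le-w_-\lambda$. Since $\bJ_w=\bO I^+_w+I^-_w\bO$, both assertions follow.
\end{proof}

\section{The Poisson primes of $\OO(G)$}\label{sec:poisson}

We need the Poisson counterpart of Theorem~\ref{thm:quantum}. This is a routine translation of the known description of the symplectic leaves.

First we identify $R_w$. At $v=1$, the module $V^\pm_w(\lambda)$ is the linear span of the cone over the Schubert variety $\overline{B_\pm w_\pm B_\pm}/B_\pm$. So $I^\pm_w$ spans the multihomogeneous ideal of this variety, and inverting the $c_i^\pm$ restricts us to its open cell. Thus $spec(R_w)$ is the scheme-theoretic preimage of a product of two cells under the smooth map $G\to G/B_+\times G/B_-$. In particular it is smooth, and $R_w$ is the coordinate ring of the double Bruhat cell
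\[G^w=B_+w_+B_+\cap B_-w_-B_-.\]
These cells partition $G$. Put $\zeta_w=(z_1,\dots,z_d):G^w\to(k^\times)^d$, and regard $R_w$ as a $Z_w$-algebra through $\zeta_w$.

\begin{theorem}\label{thm:leaves}
\cite[Theorem~2.3]{KZ}, \cite[Theorem~4.6]{Ya} For $k=\mathbb{C}$, the symplectic leaves of $G$ are the fibres of the maps $\zeta_w$, $w\in W\times W$.
\end{theorem}

\begin{corollary}\label{cor:poisson}
For $\pp\in spec(Z_w)$, let $P_R(w,\pp)$ be the preimage of $\pp R_w$ in $R$. Then $(w,\pp)\mapsto P_R(w,\pp)$ is a bijection $\bigsqcup_w spec(Z_w)\to pspec(R)$, and $P_R(w,\pp)$ is Poisson primitive if and only if $\pp$ is maximal.
\end{corollary}

\begin{proof}
The weights of the $z_j$ for the right action of $T$ are linearly independent, so $\zeta_w$ is equivariant for a transitive action on its target. It is therefore surjective and, by generic smoothness, smooth. Over $\mathbb{C}$, Theorem~\ref{thm:leaves} says that its fibres are irreducible and that their tangent spaces are spanned by the Hamiltonian vector fields $\{f,-\}$, $f\in R$. These are constructible conditions on data defined over $\mathbb{Q}$, so they also hold over $k$.

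Each prime of $R$ is the preimage of a unique prime $Q$ of a unique $R_w$, and it is Poisson exactly when $Q$ is stable under the Hamiltonian vector fields. If a stable ideal vanishes at a point of a fibre, then its elements vanish to infinite order there along the fibre, and so they vanish on the whole fibre. The zero set of a stable prime $Q$ is therefore $\zeta_w^{-1}(Y)$ for some $Y$, which is closed and irreducible because $\zeta_w$ is open and surjective.

Conversely, let $\pp$ be the ideal of a closed irreducible set $Y$. Then $\pp R_w$ is prime, since $\zeta_w$ is smooth with irreducible fibres. It is stable, since the Hamiltonian vector fields kill the $z_j$. So the stable primes of $R_w$ are exactly the ideals $\pp R_w$, and $\pp R_w$ determines $\pp$. Finally, the previous paragraph shows that the largest Poisson ideal of $R$ vanishing at a point is the ideal of the fibre through that point, which is $P_R(w,\pp)$ with $\pp$ maximal.
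\end{proof}

\section{A homeomorphism between $spec(\OO_q(G))$ and $pspec(\OO(G))$}\label{sec:homeo}

\begin{definition}
By (C4), $\bB$ specializes to a basis of both $A$ and $R$. Let $\Phi_0:A\to R$ be the linear bijection which matches these two bases. Define the linear bijection $\Phi:A\to R$ by
\begin{equation}\label{eq:Phi}
\Phi(f)=q^{-\langle f,f\rangle/4}\,\Phi_0(f)\qquad\text{for homogeneous }f.
\end{equation}
\end{definition}

Both maps preserve weights, and neither depends on $w$.

\begin{theorem}\label{thm:main}
For all $w\in W\times W$ and $\pp\in spec(Z_w)$ we have
\[\Phi\big(P_A(w,\pp)\big)=P_R(w,\pp).\]
Consequently $\psi:P\mapsto\Phi(P)$ is a homeomorphism $spec(A)\to pspec(R)$, which restricts to a homeomorphism $prim(A)\to pprim(R)$.
\end{theorem}

\begin{proof}
Fix $w$. By Proposition~\ref{prop:basis}(1), $\Phi_0$ induces a bijection $A/J_w\to R/J_w$. By Proposition~\ref{prop:basis}(2), this bijection intertwines the $2r$ commuting operators $f\mapsto c_i^-f$ and $f\mapsto fc_i^+$ on the two sides. Inverting these operators turns $R/J_w$ into $R_w$ and, by \eqref{eq:comm}, turns $A/J_w$ into $A_w$. So $\Phi_0$ extends to a weight-preserving linear bijection $A_w\to R_w$ such that
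\begin{equation}\label{eq:bimod}
\Phi_0(xfy)=x\,\Phi_0(f)\,y\qquad\text{for all }f\in A_w,\ x=c^-_\mu,\ y=c^+_\lambda.
\end{equation}
Formula \eqref{eq:Phi} then extends $\Phi$ to a linear bijection $A_w\to R_w$ as well.

We claim that this extension of $\Phi$ is $Z_w$-linear. Let $z$ be one of the $z_j$, and write $z=xy$ with $x,y$ as in \eqref{eq:bimod}. For homogeneous $f\ne0$ in $A_w$, \eqref{eq:comm} gives
\[zf=q^{\langle f,y\rangle}\,xfy,\qquad fz=q^{\langle f,x\rangle}\,xfy.\]
Since $z$ is central and $q$ is not a root of unity, $\langle f,x\rangle=\langle f,y\rangle$. Taking $f=x$ and recalling that $\langle x,x\rangle=\langle y,y\rangle=0$, we see that $\langle z,z\rangle=0$. Hence for general $f$ we have $\langle zf,zf\rangle=\langle f,f\rangle+4\langle f,y\rangle$, and so
\[\Phi(zf)=q^{-\langle f,f\rangle/4-\langle f,y\rangle}\,q^{\langle f,y\rangle}\,\Phi_0(xfy)=q^{-\langle f,f\rangle/4}\,x\,\Phi_0(f)\,y=z\,\Phi(f).\]
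This proves the claim. It follows that $\Phi(\pp A_w)=\pp R_w$, and taking preimages in $A$ and $R$ gives the first assertion.

By Theorem~\ref{thm:quantum} and Corollary~\ref{cor:poisson}, $\psi$ is therefore a bijection $spec(A)\to pspec(R)$ which matches the primitive ideals with the Poisson primitive ideals. Since $\Phi$ is a bijection, $\psi$ carries the closed set $\{P:P\supseteq X\}$ onto the closed set $\{Q:Q\supseteq\Phi(X)\}$, and every closed set of $pspec(R)$ arises in this way. So $\psi$ is a homeomorphism, and so is its restriction.
\end{proof}

Taking $G=SL_3$ proves Theorem~\ref{thm:SL3}. We also recover the companion result of \cite{Fr} for $GL_2$.

\begin{corollary}
There is a homeomorphism $spec(\OO_q(GL_2))\to pspec(\OO(GL_2))$ which restricts to a homeomorphism $prim(\OO_q(GL_2))\to pprim(\OO(GL_2))$.
\end{corollary}

\begin{proof}
Take $G=SL_3$ and $w=(s,s)$ with $s$ a simple reflection. Then $A/J_w$ and $R/J_w$ are the quantum and Poisson coordinate rings of the Levi subgroup $GL_2$. Since $\Phi(J_w)=J_w$, we may restrict $\psi$ to the primes containing $J_w$.
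\end{proof}

\begin{example}
The need for the rescaling \eqref{eq:Phi} can already be seen in $\OO_q(SL_2)$, with its usual generators $a,b,c,d$. For the open stratum we have $J_w=0$, $c_1^+=c$ and $c_1^-=b$. Let $t\in k^\times$. The primitive ideal generated by $c-tb$ contains $a(c-tb)=ac-qt\,ba$. The map $\Phi_0$ sends these two elements to $c-tb$ and $a(c-qtb)$, which vanish on different two-dimensional leaves. But $\langle ac,ac\rangle=-2$ and $\langle ba,ba\rangle=2$, so $\Phi$ sends them to $c-tb$ and $q^{1/2}a(c-tb)$, as required.
\end{example}

\end{document}
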